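\documentclass[11pt]{article}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\W}{\mathcal W}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ent}{\operatorname{Ent}}
\title{Fourier extension estimates for convex hypersurfaces\\
and for negatively curved surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The exact range of strong Fourier extension estimates, known for the sphere,
is shown to hold for every compact smooth hypersurface with definite second
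fundamental form, in every dimension at least three. Off the Knapp line,
convexity alone suffices: with affine surface measure the estimate holds
uniformly over all convex bodies. The same strict range is obtained for all
smooth negatively curved surfaces in $\R^3$. The proofs rest on $L^2$
inequalities for weights built from quaternionic plurisubharmonic functions.
\end{abstract}

\section{Introduction}

The examples that limit the extension operator of a hypersurface see only
its curvature. The recent solution of the restriction problem for the sphere
uses much more, namely a conservation law tied to a quadratic equation. This
paper gives an argument that needs no such equation.

For a finite measure $\mu$ on $\R^n$, define
\[
 \E_\mu f(x)=\int e^{ix\cdot\zeta}f(\zeta)\dd\mu(\zeta).
\]
Stein's restriction conjecture concerns the surface measure $\sigma$ of a
compact smooth hypersurface $S$, possibly with boundary, whose Gaussian
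curvature does not vanish. Chung \cite[Theorem~1.1]{chung} determined the
exact range of exponents when $S$ is the sphere. The same range is valid
whenever the principal curvatures have one sign.

\begin{theorem}\label{thm:main}
Let $n\ge3$, let $S\subset\R^n$ be a compact smooth hypersurface with
definite second fundamental form, and let $1\le p,q\le\infty$. Then
$\E_\sigma$ is bounded from $L^p(S,\sigma)$ to $L^q(\R^n)$ if and only if
\begin{equation}\label{eq:region}
 q>\frac{2n}{n-1}\qquad\text{and}\qquad q\ge\frac{n+1}{n-1}\,p'.
\end{equation}
\end{theorem}

Equality in the second condition defines the Knapp line. Away from it, the
smoothness and curvature hypotheses can both be dropped. The boundary of a
convex body $\Omega$ has a Gaussian curvature $\kappa$ almost everywhere, and
its affine surface measure is $\dd\mu_\Omega=\kappa^{1/(n+1)}\dd\sigma$.

\begin{theorem}[Convex bodies]\label{thm:convex}
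Let $n\ge2$, and suppose both inequalities in \eqref{eq:region} are strict.
There is $C_{n,p,q}<\infty$ such that, for every convex body
$\Omega\subset\R^n$,
\[
 \norm{\E_{\mu_\Omega}f}_{L^q(\R^n)}
 \le C_{n,p,q}\,|\Omega|^{\frac{n-1}{(n+1)p'}-\frac1q}
 \norm f_{L^p(\mu_\Omega)}.
\]
\end{theorem}

In particular, the strict range holds for compact $C^2$ hypersurfaces with
definite second fundamental form. In three dimensions the other sign of the
curvature can be treated too.

\begin{theorem}[Negative curvature]\label{thm:negative}
Let $S\subset\R^3$ be a compact smooth surface with negative Gaussian
curvature. Then $\E_\sigma$ is bounded from $L^p(S,\sigma)$ to $L^q(\R^3)$
whenever $q>3$ and $q>2p'$.
\end{theorem}

The strict range for the sphere and the paraboloid is due to OpenAI
\cite{oai}, and Chung's theorem builds on it. For general positively curved
surfaces, the diagonal estimate was proved in $\R^3$ in \cite{oai3}. Temur
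\cite{temur} deduced square function estimates for elliptic quadrics from
\cite{oai}, and notes that general elliptic hypersurfaces need a further
argument. For negative curvature the best range we know of is $q>22/7$, due
to Demeter and Wu \cite{DW} for the hyperbolic paraboloid and to Guo, Liu and
Xi \cite{GLX} in general. The uniform estimate for convex plane curves goes
back to Sj\"olin \cite{sjolin}. In higher dimensions, affine estimates were
known for special classes or exponents; see \cite{li,stovall} and the
references there.

Two cases are not settled here. One is an indefinite second fundamental form
with $n\ge4$. The other is the Knapp line in Theorems~\ref{thm:convex}
and~\ref{thm:negative}. For work on that line in negative curvature, see
\cite{CS}.

The proof begins by majorizing the indicator of a set by a weight, at a
logarithmic cost in $L^n$. The weight controls its own averages over all
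product sets, in all affine coordinates. It is constructed with the
quaternionic Monge--Amp\`ere operator in three real variables per coordinate.
The idea of using this operator is taken from \cite{oai}, as explained by
Wang \cite{wang}, although we use no theorem from those papers.

An entropy argument turns the product property into a weighted
Loomis--Whitney inequality. Iterating it, as in Guth's proof of multilinear
Kakeya \cite{guthshort}, controls all waves whose normals avoid a bounded
number of hyperplanes. The remaining waves are handled by induction on
dimension and scale, following \cite{bourgain,BG,guth}. The outcome,
\eqref{eq:W} below, is Stein's weighted inequality for our weights. For
general weights an inequality of this form fails by a power \cite{cairo}.

\subsection*{Conventions and organization}

Put $d=n-1$ and $p_c=2n/(n-1)$. The spectrum of a function is the support of
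its Fourier transform. The mean of $w$ over a set $U$ is $w(U)$. Implicit
constants may depend on the fixed parameters of the statement being proved,
but not on the weight, its constant $A$, or the scales.

Fix an even function $\Phi\asymp(1+|x|)^{-n-1}$ with integral one and
spectrum in the unit ball, and put $\av g_r=g*r^{-n}\Phi(\cdot/r)$. For
$g\ge0$ and $r\le s$,
\begin{equation}\label{eq:av}
 \av g_r(x+y)\lesssim\Bigl(1+\frac{|y|}r\Bigr)^{n+1}\av g_r(x),\quad
 \av{\av g_r}_s\lesssim\av g_s,\quad
 \av g_r\lesssim\Bigl(\frac sr\Bigr)^n\av g_s.
\end{equation}
Also $g\lesssim\av g_1$ if $g$ has spectrum in a fixed ball. For a unit
vector $e$ and $w\ge0$, put
\[
 w_R^*(e)=\sup_x\int_{-R}^Rw(x+te)\dd t.
\]
If a Schwartz function $F$ has spectrum in a slab of width $O(1/R)$ normal to
$e$, then $|F(x)|^2\lesssim\int|F(x+Rte)|^2(1+|t|)^{-2}\dd t$. Hence
\begin{equation}\label{eq:flat}
 \int|F|^2w\lesssim R^{-1}w_R^*(e)\norm F_2^2.
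\end{equation}

After recalling necessity, we construct the weights in
Section~\ref{sec:weights} and prove the transverse estimate in
Section~\ref{sec:transverse}. Sections~\ref{sec:convex}
and~\ref{sec:negative} prove \eqref{eq:W} for the two classes of surfaces.
Section~\ref{sec:transfer} removes the local loss and proves the theorems.

\section{Necessary conditions}

The two classical tests apply near any interior point of $S$.

\begin{proposition}\label{prop:nec}
Let $S$ be smooth with nonvanishing Gaussian curvature. If
$\E_\sigma:L^p(S)\to L^q(\R^n)$ is bounded, then \eqref{eq:region} holds.
\end{proposition}

\begin{proof}
For a smooth bump $f$ with small support, stationary phase gives
$|\E_\sigma f(x)|\asymp|x|^{-d/2}$ for large $x$ in an open cone. This forces
$q>p_c$. If $f$ is the indicator of a cap of radius $h$, then
$|\E_\sigma f|\gtrsim h^d$ on a box of volume comparable to $h^{-d-2}$. Thus
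$h^{d-(d+2)/q}\lesssim h^{d/p}$ as $h\to0$, which is the second condition.
\end{proof}

\section{Weights from quaternionic potentials}\label{sec:weights}

For $A\ge1$, let $\W_n(A)$ consist of the bounded continuous functions
$w:\R^n\to(0,\infty)$ such that
\begin{equation}\label{eq:product}
 \int_{[-1,1]^n}w\Bigl(x+\sum_{i=1}^nt_iv_i\Bigr)\prod_{i=1}^n\rho_i(t_i)\dd t
 \le A\alpha\,w(x)
\end{equation}
for all $x,v_1,\dots,v_n\in\R^n$, all $\alpha\ge1$, and all probability
densities $\rho_i\le\alpha$ on $[-1,1]$. The point is that $\alpha$ appears
to the first power rather than the $n$-th.

The $v_i$ may be dependent. So the class is affine invariant, and
restrictions to affine hyperplanes belong to $\W_{n-1}(A)$. It is closed
under averaging of translates. Averaging over cubes centred at $x$ gives
\begin{equation}\label{eq:A1}
 \av w_r\lesssim Aw\qquad(r>0).
\end{equation}

\begin{proposition}\label{prop:majorant}
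Let $R\ge2$, and let $E\subset B(0,R)$ be a nonempty union of unit balls.
There is $w\in\W_n(C_n\log R)$ with $w\ge1$ on $E$ and
\[
 \int_{S^{n-1}}w_R^*(e)^n\dd e\lesssim(\log R)^{2n}|E|.
\]
\end{proposition}

\subsection{The quaternionic Hessian}

Write points of $(\R^3)^n$ as $X=(X_1,\dots,X_n)$ with $X_a=(x_a,y_a,z_a)$,
and regard $\R^n$ as the subspace $y=z=0$. Identify $\R^3$ with the imaginary
quaternions. For real $u$ put
\[
 D_a=\mathbf i\,\partial_{x_a}+\mathbf j\,\partial_{y_a}
     +\mathbf k\,\partial_{z_a},\qquad
 Hu=\bigl(D_a\overline{D_b}\,u\bigr)_{a,b=1}^n .
\]
This is a Hermitian quaternionic matrix with trace $\Delta u$. A continuous
$u$ is \emph{plurisubharmonic} (psh) if $Hu\ge0$ in the sense of
distributions. Such functions are subharmonic. The chain rule
\begin{equation}\label{eq:chain}
 H\bigl(G(u_1,\dots,u_k)\bigr)=\sum_i\partial_iG\,Hu_i
 +\sum_{i,j}\partial_i\partial_jG\,(Du_i)(Du_j)^*
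\end{equation}
and approximation show that convex nondecreasing functions of psh functions,
such as their maximum, are psh. A substitution $X_a=\sum_iV_{ai}Z_i$ with $V$
real replaces $Hu$ by $V^{\mathsf T}(Hu)V$, so it also preserves the class.

The Moore determinant of Hermitian quaternionic matrices is a real
homogeneous polynomial of degree $n$. It equals the product of the
eigenvalues and satisfies
\begin{equation}\label{eq:moore}
 \det(CMC^*)=\det M\,\det(CC^*);
\end{equation}
see \cite[Section~1]{alesker}. Let $[M_1,\dots,M_n]$ be the symmetric
multilinear form with $[M,\dots,M]=\det M$. If $C$ has columns
$k_1,\dots,k_n$, then \eqref{eq:moore} for diagonal $M$ gives
\[
 n!\,[k_1k_1^*,\dots,k_nk_n^*]=\det(CC^*)\ge0.
\]
Hence the form is nonnegative on positive semidefinite matrices. We write
$[u_1,\dots,u_n]$ for $[Hu_1,\dots,Hu_n]$, and $u^{(k)}$ for an entry
repeated $k$ times. The next identity is standard in this theory.

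\begin{lemma}\label{lem:parts}
If $u_0,\dots,u_n$ are smooth and one has compact support, then
$\int u_0[u_1,\dots,u_n]$ is symmetric in $u_0,\dots,u_n$.
\end{lemma}

\begin{proof}
After inserting cutoffs, all the functions have compact support. The integral
is then a constant multiple of
\[
 \int_{k_0+\dots+k_n=0}\det(CC^*)\prod_{j=0}^n\widehat u_j(k_j),
 \qquad C=(k_1,\dots,k_n).
\]
Replacing $k_1$ by $k_0$ multiplies $C$ on the right by a real matrix of
determinant $-1$. By \eqref{eq:moore}, this leaves $\det(CC^*)$ unchanged.
\end{proof}

\subsection{An envelope and a product inequality}

The first lemma adapts the envelopes of Bedford and Taylor \cite{BT} and an
integration by parts of B\l ocki \cite{blocki}.

\begin{lemma}\label{lem:envelope}
For $E$ as in Proposition~\ref{prop:majorant}, there is a psh function $u$
equal to $-1$ within distance one of $E$, with
\[
 -\min\{1,CR/|X|\}\le u<0,\qquad
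 \int_{|x|\le9R^3,\ |(y,z)|\le1}|u|^n\lesssim(\log R)^n|E|.
\]
\end{lemma}

\begin{proof}
Choose a smooth $0\le\psi\le1$ on $\R^{3n}$, equal to one within distance one
of $E$, supported within distance two, and with first and second derivatives
$O(1)$. Let $\mathcal F$ be the set of psh functions $v\le-\psi$, and let
$u=\sup\mathcal F$. The function $(1+|Z|^2)^{-1/2}$ is superharmonic on
$\R^3$. So $\mathcal F$ contains $-1$ and each $-CR(1+|X_a|^2)^{-1/2}$, which
gives the lower bound.

If $v\in\mathcal F$, then $v(\cdot+h)-C|h|\in\mathcal F$, so $u$ is
Lipschitz. Since $\mathcal F$ is closed under maxima, Dini's theorem gives
$u\in\mathcal F$. The maximum principle gives $u<0$. Next,
$\frac12(u(\cdot+h)+u(\cdot-h))-C|h|^2\in\mathcal F$, so $D^2u\le C$.
Together with $\Delta u\ge0$, this gives $\norm{D^2u}_\infty\lesssim1$.

Suppose $u$ is twice differentiable at $X_0\notin\operatorname{supp}\psi$,
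with second Taylor polynomial $P$, and that $HP$ is positive definite. Put
$P_1=P-2\epsilon|X-X_0|^2+\epsilon r^2$. For small $\epsilon$ and then small
$r$, this function is psh, negative on $B(X_0,r)$, and less than $u$ near the
boundary of that ball. Replacing $u$ by $\max\{u,P_1\}$ on the ball
contradicts maximality. Thus $\det Hu=0$ almost everywhere off
$\operatorname{supp}\psi$, and
\begin{equation}\label{eq:mass}
 \int\det Hu\lesssim|E|.
\end{equation}

Let $\chi\ge0$ be smooth and convex, with $-1\le\chi'\le0$, $\chi(s)=0$ for
$s\ge-R^{-3}$, and $\chi(s)\ge-s-2R^{-3}$. Let $u_\delta$ be a mollification
of $u$. Then $\varphi=\chi(u_\delta)$ is supported in $B=B(0,CR^4)$. Put
\[
 v=\log(1+|y|^2+|z|^2)-L,
\]
with $L\asymp\log R$ chosen so that $-L\le v\le0$ on $B$. In the variables
$\zeta=y+\mathbf iz$ one has
$Hv=(4\partial_{\bar\zeta_a}\partial_{\zeta_b}v)$. This is the Fubini--Study
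matrix, up to a constant. So $v$ is psh, and $\det Hv\gtrsim1$ for
$|\zeta|\le1$.

Put $I_k=\int_B\varphi^k[v^{(k)},u_\delta^{(n-k)}]$ for $0\le k\le n$. By
\eqref{eq:chain}, $H(\varphi^k)\ge-k\varphi^{k-1}Hu_\delta$. For $k\ge1$,
Lemma~\ref{lem:parts} therefore gives
\[
 I_k=\int_Bv\,[\varphi^k,v^{(k-1)},u_\delta^{(n-k)}]\le kL\,I_{k-1}.
\]
Let $\delta\to0$. Bounded convergence and \eqref{eq:mass} yield
$\int\chi(u)^n\det Hv\lesssim L^n|E|$. Since $|u|\le\chi(u)+2R^{-3}$, the
lemma follows.
\end{proof}

The second lemma is an estimate of Chern--Levine--Nirenberg type.

\begin{lemma}\label{lem:cln}
Let $U\le0$ be smooth and psh on $(\R^3)^n$, and let $M\ge1$. Let
$\nu_1,\dots,\nu_n$ be smooth probability densities supported in
$B(0,2)\subset\R^3$. Suppose $h_i=\nu_i*|\cdot|^{-1}$ satisfies
$h_i\lesssim M$ everywhere and $h_i\gtrsim M$ on $\operatorname{supp}\nu_i$.
Then
\[
 \int|U(Z)|\prod_i\nu_i(Z_i)\dd Z\lesssim M|U(0)|.
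\]
\end{lemma}

\begin{proof}
The function $G(h)=(\sum_ih_i^{-1})^{-1}$ is concave and increasing. Put
$v(Z)=-G(h_1(Z_1),\dots,h_n(Z_n))$. By \eqref{eq:chain},
\[
 Hv\ge\operatorname{diag}\bigl(4\pi\nu_i\,G^2/h_i^2\bigr),\qquad
 \det Hv\gtrsim\prod_i\nu_i(Z_i).
\]
Moreover $|v|\lesssim M$, and $-1\le v\le0$ for $|Z|\ge r_0=3\sqrt n$.

Put $\ell=|Z|^2-(r_0+1)^2-2$. Let $\chi$ be smooth and convex, with
$\chi(s)=0$ for $s\le-1$ and $\chi(s)=s$ for $s\ge1$. Define $\tilde v=v$ for
$|Z|\le r_0+1$ and $\tilde v=\ell+\chi(v-\ell)$ for $|Z|\ge r_0$. The
definitions agree on the overlap. The function $\tilde v$ is smooth and psh,
and it equals $\ell$ outside $B=B(0,r_0+2)$. Lemma~\ref{lem:parts} gives
\begin{align*}
 \int_B|U|\,(\det H\tilde v-\det H\ell)
 &=\sum_{k=0}^{n-1}\int_B(\ell-\tilde v)[U,\tilde v^{(k)},\ell^{(n-1-k)}]\\
 &\lesssim M\sum_{k=0}^{n-1}\int_B[U,\tilde v^{(k)},\ell^{(n-1-k)}].
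\end{align*}
By the same lemma with $u_0=1$, each $\tilde v$ in the last integral can be
replaced by $\ell$. The right side is thus a constant times
$M\int_B\Delta U$. Finally, subharmonicity gives
$\int_B(\Delta U+|U|)\lesssim\int_{2B}|U|\lesssim|U(0)|$.
\end{proof}

\subsection{Construction of the majorant}

\begin{proof}[Proof of Proposition~\ref{prop:majorant}]
Let $u_1$ be the convolution of the function in Lemma~\ref{lem:envelope} with
a smooth, radially nonincreasing probability density supported in the unit
ball. The ball means of the superharmonic function $|u|$ do not increase with
the radius. Hence
\begin{equation}\label{eq:harnack}
 |u_1(X)|\lesssim|u|\bigl(B(X',2)\bigr)\le|u_1(X')|\qquad(|X-X'|\le1).
\end{equation}
Put $w=R^{-3}+|u_1|$ on $\R^n$. Then $w\ge1$ on $E$, and
\begin{equation}\label{eq:wsize}
 w(x)\le R^{-3}+\frac{CR}{R+|x|},\qquad
 \int_{B(0,8R^3)}w^n\lesssim(\log R)^n|E|.
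\end{equation}

We check \eqref{eq:product}. If some $|v_i|>R^5$, integrate in $t_i$ first.
By \eqref{eq:wsize} the result is $O(\alpha R^{-3})$, which suffices.
Otherwise put
\[
 N=\lceil R^5\rceil,\qquad M=\alpha\log N,\qquad r=(NM)^{-1}.
\]
For $\omega\in(0,1)^n$ and $1\le k\le N$, let $t_{i,k}$ be the quantile of
$\rho_i$ at level $(k-\omega_i)/N$. Then
$|t_{i,k}-t_{i,k'}|\ge|k-k'|/(N\alpha)$. Let $\nu_i$ be the average of $N$
normalized bumps of radius $r$ centred at the points $(t_{i,k},0,0)$. Its
potential is comparable to
\[
 \frac1N\sum_k\frac1{r+|Z-(t_{i,k},0,0)|},
\]
so it satisfies the hypotheses of Lemma~\ref{lem:cln}. Apply that lemma to
$U(Z)=u_1(X)$, where $X_a=(x_a,0,0)+\sum_i(v_i)_aZ_i$. Since $r|v_i|\le1$,
\eqref{eq:harnack} gives
\[
 N^{-n}\sum_{k_1,\dots,k_n}\Bigl|u_1\Bigl(x+\sum_it_{i,k_i}v_i\Bigr)\Bigr|
 \lesssim M|u_1(x)|.
\]
Averaging in $\omega$ proves \eqref{eq:product} with $A\lesssim\log R$.

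It remains to bound $w_R^*(e)$. Segments centred at $|x|\ge2R^2$ contribute
$O(1)$. If $|x|\le2R^2$ and $4R^3\le s\le8R^3$, the segment $x+[-R,R]e$ lies
within distance one of the line through $x$ and $se$. Use \eqref{eq:harnack},
and then \eqref{eq:product} on that line with $\alpha\asymp s/R$. This gives
$w_R^*(e)\lesssim1+As\,w(se)$. Raise to the power $n$, integrate against
$s^{-1}\dd s\dd e$, and apply \eqref{eq:wsize}.
\end{proof}

\section{A weighted transverse estimate}\label{sec:transverse}

Throughout this section $n\ge2$ and $w\in\W_n(A)$.

\subsection{Colouring a grid}

Cut a parallelepiped $U$ into $b^n$ congruent cells, where $b=2^k\ge2$. A
\emph{row in direction $i$} consists of the $b$ cells obtained by varying the
$i$-th index.

\begin{lemma}\label{lem:colour}
For $\epsilon>0$ there is $C=C(n,\epsilon)$ with the following property. The
cells can be coloured by $1,\dots,n$ so that, in every row in direction $i$,
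the cells $U'$ of colour $i$ satisfy
\[
 b^{-1}\sum w(U')\le CA^Cb^\epsilon\,w(U).
\]
\end{lemma}

\begin{proof}
Normalize $w(U)=1$. Cells with $w(U')\le1$ are coloured arbitrarily. The rest
form $O(k)$ classes $\lambda<w(U')\le2\lambda$, with $1\le\lambda\le b^n$.
Fix a class and put $\beta=G/\lambda$, where $G\ge1$ is chosen below.
Whenever a row contains at least one and at most $\beta b$ uncoloured cells
of the class, colour them with the direction of the row. Each row is used at
most once. It suffices to show that this exhausts the class for some
$G\le CA^Cb^{\epsilon/2}$.

Suppose a nonempty set $E$ of cells remains. Every row meeting $E$ does so in
more than $\beta b$ cells, so $b^{-n}\le\beta<1$. Fix a large integer $T$,
and put $J=T^2$ and $a=\beta^{-1/J}$.

\emph{Blocks of digits.}
Index the cells by $x=(x_1,\dots,x_n)$, each $x_i$ having $k$ binary digits.
For $x\in E$, consider the cells of $E$ in the row through $x$ in direction
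$i$. Let $d_{i,l}(x)$ be $2^l$ times the proportion of them that share the
first $l$ digits of $x_i$. Then
\[
 d_{i,0}=1,\qquad d_{i,l+1}\le2d_{i,l},\qquad d_{i,k}\le a^J.
\]
For $0<m<J$, let $l_{i,m}$ be the first $l$ with $d_{i,l}\ge a^m$, or $k$ if
there is none. Put $l_{i,m}=0$ for $m\le0$ and $l_{i,m}=k$ for $m\ge J$.
These integers are constant on some $E'\subset E$ with
$|E'|\ge(k+1)^{-nJ}|E|$. Freeze them at those values. Then
\begin{equation}\label{eq:blocks}
 q_{i,m}:=d_{i,l_{i,m}}/d_{i,l_{i,m-1}}\le2a\quad\text{on }E'.
\end{equation}

Let $x$ be uniformly distributed on $E'$, and let $Y_{i,m}$ be the first
$l_{i,m}$ digits of $x_i$. Choose delays $o_1,\dots,o_n\in\{1,\dots,T\}$. Let
$U_j$ be the box determined by $(Y_{i,j-o_i})_{i=1}^n$. Thus $U_0=U$, and
$U_{J+T}$ is the cell $x$.

\emph{One step.}
Given $U_{j-1}$, let $\pi$ be the conditional law of $U_j$ and let $\pi_i$ be
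its $i$-th marginal. Let $\rho_i\le b$ be the density of $\pi_i$ with respect
to the uniform law, and put $\alpha=\max\{1,\rho_1,\dots,\rho_n\}$. Summing
over the possible subboxes $U'$, we have
\[
 \sum_{U'}\frac{w(U')}{\alpha(U')}\prod_i\pi_i(U')\lesssim Ak\,w(U_{j-1}).
\]
Indeed, for each $0\le s\le k$ the function $\rho_i\mathbf1_{\rho_i\le2^s}$
lies below a probability density bounded by $2^s+1$. So \eqref{eq:product},
at any point of $U_{j-1}$, controls the terms with $\alpha\asymp2^s$.
Jensen's inequality now gives
\begin{equation}\label{eq:jensen}
 \mathbb E\log\frac{w(U_j)}{w(U_{j-1})}
 \le\log(CAk)+\log\mathbb E\alpha+\mathbb E\log\frac{\pi}{\prod_i\pi_i}.
\end{equation}

Set $\rho_i=0$ on boxes $U_{j-1}$ that miss $E'$, and let $m=j-o_i$. Under
the uniform law on $E$, condition on $Y_{i,m-1}$ and on all coordinates other
than $x_i$. These determine $U_{j-1}$, and $Y_{i,m}$ has conditional density
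$q_{i,m}$. So $\rho_i/q_{i,m}$ has mean at most one over $E$. By
\eqref{eq:blocks},
\begin{equation}\label{eq:alpha}
 \mathbb E\alpha\le1+2na(k+1)^{nJ}.
\end{equation}

\emph{Choice of delays.}
Put $Z_{i,j}=(Y_{i',j-o_{i'}})_{i'\ne i}$. By the chain rule for Shannon
entropy, the last term of \eqref{eq:jensen} is at most the sum over $i$ of
\[
 \Ent(Y_{i,m}\mid Y_{i,m-1},Z_{i,m+o_i-1})
 -\Ent(Y_{i,m}\mid Y_{i,m-1},Z_{i,m+o_i}),\qquad m=j-o_i.
\]
Fix $i$, $m$ and the other delays. The sum of these differences over $o_i$
telescopes, and is at most $\Ent(Y_{i,m}\mid Y_{i,m-1})$. Summing over $m$
gives at most $\log b$. Hence, for some choice of delays, the last terms of
\eqref{eq:jensen} add up to at most $(n/T)\log b$.

Sum \eqref{eq:jensen} over $1\le j\le J+T$. Since
$a^{J+T}\le\beta^{-1}b^{n/T}$, \eqref{eq:alpha} gives
\[
 G=\beta\lambda\le b^{2n/T}\bigl(CA(k+1)^{nJ+1}\bigr)^{J+T}.
\]
Take $T>4n/\epsilon$, and let $G$ be twice the right side. Then $E$ cannot
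exist.
\end{proof}

\subsection{Passage to a larger scale}

With many directions in general position, the colourings control all but
$n-1$ of them at each point.

\begin{lemma}\label{lem:step}
Let $m\ge n$, and let $e_1,\dots,e_m$ be unit vectors, any $n$ of which have
determinant at least $\nu$ in modulus. Let $g_i\ge0$ be integrable, and
suppose $\av{g_i}_r$ has spectrum in $\{|\zeta\cdot e_i|\le L/(rb)\}$. For
$\epsilon>0$ there is $C=C(n,\epsilon)$ with
\[
 \int\av w_r\prod_i\av{g_i}_r^{1/m}
 \lesssim_{n,\epsilon,m,L}(A/\nu)^Cb^{\epsilon+n^2/m}
 \int\av w_{rb}\prod_i\av{g_i}_{rb}^{1/m}.
\]
\end{lemma}

\begin{proof}
Put $\tilde g_i(x)=\int\av{g_i}_r(x+rbte_i)(1+|t|)^{-n-3}\dd t$. The spectral
hypothesis gives $\av{g_i}_r\lesssim\tilde g_i$, and \eqref{eq:av} gives
$\av{\tilde g_i}_{rb}\lesssim\av{g_i}_{rb}$. Fix a cube $B$ of side $rb$, and
let $P_i$ be the value of $|B|\av w_{rb}\av{g_i}_{rb}$ at its centre.

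For each set $I$ of $n$ indices, enclose $B$ in a parallelepiped $U$ whose
edges have length $Crb/\nu$ and directions $e_i$, $i\in I$. Colour its cells
by $I$ using Lemma~\ref{lem:colour}. On a row in direction $e_i$, the
function $\tilde g_i$ varies by a factor $O(\nu^{-C})$. By \eqref{eq:A1}, the
integral of $\av w_r\av{g_i}_r$ over the cells of colour $i$ is therefore
\[
 \lesssim(A/\nu)^Cb^\epsilon w(U)\int_U\tilde g_i
 \lesssim(A/\nu)^{C'}b^\epsilon P_i.
\]
Let $G_i$ be the union of these cells over all $I\ni i$, and put
$\chi_i=\mathbf1_{G_i}+b^{-n}$. By \eqref{eq:av},
$\int_B\av w_r\av{g_i}_r\lesssim b^nP_i$. Thus
\[
 \int_B\chi_i\av w_r\av{g_i}_r\lesssim(A/\nu)^{C'}b^\epsilon P_i.
\]
A point of $B$ lies outside at most $n-1$ of the $G_i$, so
$\prod_i\chi_i^{1/m}\ge b^{-n^2/m}$. Apply H\"older's inequality on $B$ and
sum over a tiling.
\end{proof}

\subsection{Reduction to hyperplanes}

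Let $R\ge2$ and $K\ge10$. Consider finitely many Schwartz functions $F_j$
with spectra $\theta_j\subset B(0,L)$, and unit vectors $N_j$, such that
\begin{enumerate}
\item[(a)] each $\theta_j$ lies within distance $1/R$ of at most $L$ of the
sets $\theta_{j'}$;
\item[(b)] $|(\zeta-\zeta')\cdot N_j|\le L|N_j-N_{j'}||\zeta-\zeta'|+L/R$
for all $\zeta\in\theta_j$ and $\zeta'\in\theta_{j'}$.
\end{enumerate}
Partition the indices into at most $LK^n$ groups $\tau$, and put
$F_\tau=\sum_{j\in\tau}F_j$. Tile $\R^n$ by cubes $B$ of side $K^2$. Call
$\tau$ \emph{tangent} to a linear hyperplane $V$ if $\dist(N_j,V)<1/K$ for
some $j\in\tau$.

\begin{proposition}\label{prop:broad}
For $\epsilon>0$ there is $C_1=C_1(n,\epsilon)\ge n$ with the following
property. One can attach at most $C_1$ hyperplanes to each $B$ so that, if
$\mathcal G_B$ is the set of groups tangent to none of them,
\[
 \sum_B\int_B\Bigl(\sum_{\tau\in\mathcal G_B}|F_\tau|\Bigr)^2w
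 \lesssim_{n,\epsilon,L}(AK)^{C_1}R^\epsilon\sum_j\int|F_j|^2w.
\]
\end{proposition}

\begin{proof}
Assume $\epsilon\le1$. Fix integers $m\ge n^2/\epsilon$ and
$J\ge n(m+2)/\epsilon$. Let $b$ be a power of two with $R\le b^J\le2^JR$.
Refine the groups into $P\lesssim(Kb)^n$ sets $\omega$, in each of which the
$N_j$ differ by at most $1/b$. Let $e_\omega$ be one of these vectors, and
put $g_\omega=|F_\omega|^2$. By (b), for $rb\le b^J$ the spectrum of
$\av{g_\omega}_r$ lies in $\{|\zeta\cdot e_\omega|\lesssim1/(rb)\}$.

For each $B$ select $\omega_1,\omega_2,\dots$ as follows. Call $\omega$
eligible if $e_\omega$ has distance at least $1/K$ from every span of at most
$n-1$ vectors already selected. Select an eligible $\omega$ maximizing
$\av{g_\omega}_1$ at the centre of $B$. Stop after $m$ selections, or when
nothing is eligible. Attach to $B$ one hyperplane containing each of the
spans.

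If $\mathcal G_B$ is nonempty, the sets $\omega$ in its groups were always
eligible. So there were $m$ selections, and by \eqref{eq:av},
\[
 \Bigl(\sum_{\tau\in\mathcal G_B}|F_\tau|\Bigr)^2
 \lesssim P^2K^C\prod_{i=1}^m\av{g_{\omega_i}}_1^{1/m}\quad\text{on }B.
\]
Any $n$ of the selected vectors have determinant at least $K^{-n}$ in
modulus. There are at most $P^m$ such tuples. For each, integrate the product
against $w$ over $\R^n$. By \eqref{eq:av}, $w$ may be replaced by $\av w_1$.
Applying Lemma~\ref{lem:step} at $r=1,b,\dots,b^{J-1}$ bounds the integral by
a constant times
\[
 (AK)^{C}R^{2\epsilon}\max_\omega\int|F_\omega|^2\,\av{\av w_{b^J}}_{b^J}.
\]
The last weight has spectrum in $\overline B(0,1/R)$ and is $O(Aw)$. By (a),
the last integral is therefore $O(A)\sum_j\int|F_j|^2w$. Since
$P^{m+2}\lesssim K^CR^\epsilon$, the claim follows with $3\epsilon$ in place
of $\epsilon$.
\end{proof}

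In the next two sections, $\psi_B$ denotes a Schwartz function with spectrum
in $B(0,K^{-2})$, chosen so that $|\psi_B|\ge1$ on $B$ and
$\sum_B|\psi_B|^2\lesssim1$.

\section{Weighted orthogonality for convex bodies}\label{sec:convex}

\subsection{Macbeath regions}

For an interior point $\xi$ of a convex body $\Omega$, put
\[
 M(\xi)=M_\Omega(\xi)=(\Omega-\xi)\cap(\xi-\Omega),
\]
and let $\norm\cdot_\xi$ be the norm with this unit ball. The sets
$\xi+M(\xi)$ were introduced by Macbeath \cite{macbeath}. They satisfy
\begin{equation}\label{eq:mac}
 (1-t)M(\xi)\subset M(\xi')\subset(1+t)M(\xi)
 \qquad(\norm{\xi'-\xi}_\xi\le t<1).
\end{equation}
The first inclusion is immediate. For the second, write $\xi'=\xi+tz$ with
$z\in M(\xi)$. Then $\xi\pm y/(1+t)$ is a convex combination of $\xi'\pm y$
and $\xi-z$.

Points $\xi_j$ are \emph{$t$-separated} if
$\norm{\xi_{j'}-\xi_j}_{\xi_j}\ge t$ whenever $j\ne j'$. For $L\ge2$, a
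finite family of Schwartz functions $F_j$ is \emph{$L$-adapted} to $\Omega$
if there are $1/L$-separated centres $\xi_j$ such that $F_j$ has spectrum in
$\xi_j+(1-1/L)M(\xi_j)$. We record three properties.

\emph{Packing.} By \eqref{eq:mac}, the sets $\xi_j+M(\xi_j)/(4L)$ are
disjoint. For fixed $c<1$, intersecting sets $\xi_j+cM(\xi_j)$ have
comparable shapes, so each meets $O_{c,L}(1)$ others.

\emph{Restriction.} Suppose a convex body $\Omega'\subset\Omega$ contains the
sets $\xi_j+M(\xi_j)$ of a subfamily. Then these sets are the same for
$\Omega'$, and the subfamily is $L$-adapted to $\Omega'$.

\emph{Grouping.} Let $\pi$ be the orthogonal projection onto a subspace $V$,
possibly $\R^n$, and let $\Omega'\supset\pi\Omega$ be a convex body in $V$.
Then $\pi M_\Omega(\xi)\subset M_{\Omega'}(\pi\xi)$. Choose a maximal
$1/(20L)$-separated subset $\{\zeta_\tau\}$ of $\{\pi\xi_j\}$. By
\eqref{eq:mac}, each $j$ can be assigned to a group $\tau$ with
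$\norm{\pi\xi_j-\zeta_\tau}_{\zeta_\tau}\le1/(10L)$. The sums $F_\tau$,
restricted to any translate of $V$, are then $20L$-adapted to $\Omega'$, and
\begin{equation}\label{eq:group}
 \pi\bigl(\xi_j+M_\Omega(\xi_j)\bigr)\subset\zeta_\tau+2M_{\Omega'}(\zeta_\tau)
 \qquad(j\in\tau).
\end{equation}

\subsection{The square function inequality}

\begin{theorem}\label{thm:square}
For $n\ge1$, $\gamma>0$ and $L\ge2$ there is $C=C(n,\gamma,L)$ with the
following property. If $(F_j)$ is $L$-adapted to a convex body
$\Omega\subset\R^n$, with $|M(\xi_j)|\ge|\Omega|/\Lambda$ for all $j$, then
\begin{equation}\label{eq:square}
 \int\Bigl|\sum_jF_j\Bigr|^2w\le CA^C\Lambda^\gamma\sum_j\int|F_j|^2w
 \qquad(w\in\W_n(A)).
\end{equation}
\end{theorem}

\begin{proof}
For $n=1$ there are $O(\log2\Lambda)$ centres, and Cauchy--Schwarz suffices.
Assume the theorem in dimension $n-1$. Call $\gamma$ admissible if the
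assertion holds in dimension $n$ for every $L$. There are $O(\Lambda)$
centres, so $\gamma=1$ is admissible. Suppose the infimum $\gamma_0$ of the
admissible exponents is positive. Let $\gamma>\gamma_0$, and put
\[
 \epsilon=\gamma_0/2,\qquad c=\frac{\gamma_0}{4C_1(n,\epsilon)},\qquad
 K=\Lambda^c.
\]
We may assume that $K$ is large in terms of $L$. By John's theorem and affine
invariance, we may also assume $B(0,1)\subset\Omega\subset\overline B(0,n)$.

\emph{The groups.}
Let $\delta_j=\dist(\xi_j,\partial\Omega)$, and let $N_j$ be the outer normal
at a nearest boundary point. Then
$\delta_j^n\lesssim|M(\xi_j)|\lesssim\delta_j$. At a cost $O(\log\Lambda)$,
assume $2L/R\le\delta_j\le4L/R$, with $R\lesssim\Lambda$. If $R\le K$ there
are $O(K^n)$ centres, and Cauchy--Schwarz gives the constant $O(K^n)$.
Suppose $R>K$.

Packing gives condition (a) of Section~\ref{sec:transverse}, with a larger
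$L$. For $\zeta,\zeta'$ in the spectra of $F_j,F_{j'}$, the supporting
hyperplanes give
\[
 (\zeta-\zeta')\cdot N_j\ge-2\delta_j,\qquad
 (\zeta-\zeta')\cdot N_{j'}\le2\delta_{j'}.
\]
This implies (b).

Group the family in $\Omega_K=\Omega+\overline B(0,1/K)$, with $\pi$ the
identity. Each $M_{\Omega_K}(\zeta_\tau)$ contains $B(0,1/K)$, so there are
$O(K^n)$ groups. At a further cost $O(\log K)$, assume
$|M_{\Omega_K}(\zeta_\tau)|\asymp v$ for all $\tau$. Restriction and
\eqref{eq:group} give
\begin{equation}\label{eq:fine}
 \int|F_\tau|^2w\lesssim A^C(v\Lambda)^\gamma\sum_{j\in\tau}\int|F_j|^2w.
\end{equation}
Apply Proposition~\ref{prop:broad}. On each cube $B$, it remains to treat
$O(1)$ sets $\mathcal T$ of groups, each tangent to one hyperplane $V$.

\emph{The tangent groups.}
The family $(\psi_BF_\tau)_{\tau\in\mathcal T}$ is $40L$-adapted to
$\Omega_K$. Let $\pi$ be the projection onto $V$. Group this family in
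$\Omega'=\pi\Omega_K$, obtaining groups $\omega$ with centres $\zeta_\omega$.
Their volume ratios are $O(K^{n-1})$. The theorem in dimension $n-1$, applied
on each translate of $V$, gives
\begin{equation}\label{eq:slice}
 \int_B\Bigl|\sum_{\tau\in\mathcal T}F_\tau\Bigr|^2w
 \lesssim A^CK^\epsilon\sum_\omega\int|\psi_BF_\omega|^2w.
\end{equation}

Each $\zeta_\omega$ equals $\pi\zeta_\tau$ for some $\tau\in\mathcal T$.
Choose $j\in\tau$ and a unit vector $e\in V$ with $|N_j-e|\lesssim1/K$. Then
$\pi\xi_j$ lies within $O(1/K)$ of the supporting hyperplane of $\Omega'$
with normal $e$. By \eqref{eq:mac},
\[
 |M_{\Omega'}(\zeta_\omega)|\lesssim|M_{\Omega'}(\pi\xi_j)|\lesssim1/K.
\]
So $\Omega_K\cap\pi^{-1}(\zeta_\omega+2M_{\Omega'}(\zeta_\omega))$ has volume
$O(1/K)$. By \eqref{eq:group} we may restrict to this body, and
\begin{equation}\label{eq:middle}
 \int|\psi_BF_\omega|^2w\lesssim A^C(Kv)^{-\gamma}
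 \sum_{\tau\in\omega}\int|\psi_BF_\tau|^2w.
\end{equation}

Combine \eqref{eq:slice} and \eqref{eq:middle}, sum over $B$, and apply
\eqref{eq:fine}. Including the term from Proposition~\ref{prop:broad}, the
constant in \eqref{eq:square} is
\[
 \lesssim A^C(\log\Lambda)^2
 \bigl(K^{C_1}\Lambda^\epsilon+K^{\epsilon-\gamma}\Lambda^\gamma\bigr)
 \le A^C(\log\Lambda)^2
 \bigl(\Lambda^{3\gamma_0/4}+\Lambda^{\gamma-c\gamma_0/2}\bigr).
\]
The number $c$ depends on neither $\gamma$ nor $L$. Taking $\gamma$ close to
$\gamma_0$ gives an admissible exponent below $\gamma_0$, a contradiction.
\end{proof}

\subsection{The weighted inequality on a graph}

Let $Q\subset\R^d$ be a ball, and put $\Gamma(\xi)=(\xi,\phi(\xi))$. Let
$N(\xi)$ be a unit normal at each point where $\phi$ is differentiable. The
inequality we need is
\begin{equation}\label{eq:W}
 \begin{gathered}
 \int|F|^2w\le C_\epsilon A^{C_\epsilon}R^{\epsilon-1}
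 \int|\widehat F(\zeta)|^2m(\zeta)\dd\zeta,\\
 m(\zeta)=\inf\{w_R^*(N(\xi)):\xi\in Q,\ |\Gamma(\xi)-\zeta|<1/R\}.
 \end{gathered}
\end{equation}
It is required for all $\epsilon>0$, $R\ge2$ and $w\in\W_n(A)$, and all
Schwartz $F$ with spectrum in the open $1/R$-neighbourhood of $\Gamma(Q)$.

\begin{proposition}\label{prop:Wconvex}
If $\Gamma(Q)$ lies in the boundary of a convex body
$\Omega\subset\overline B(0,n)$, then \eqref{eq:W} holds with constants
depending only on $n$ and $\epsilon$.
\end{proposition}

\begin{proof}
Work in $\Omega+\overline B(0,4/R)$. Choose a maximal $1/20$-separated set
$\{\xi_j\}$ in the $1/R$-neighbourhood of $\Gamma(Q)$. Each $M(\xi_j)$
contains $B(0,3/R)$. The interiors of the sets $\xi_j+\frac16M(\xi_j)$ cover
the spectrum of $F$. A smooth partition of unity gives a $20$-adapted family
with $F=\sum_jF_j$, $\sum_j|\widehat F_j|^2\le|\widehat F|^2$ and
$\Lambda\lesssim R^n$.

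Let $\zeta$ lie in the spectrum of $F_j$, and let
$|\Gamma(\xi)-\zeta|<1/R$. Then $\Gamma(\xi)\in\xi_j+\frac12M(\xi_j)$, so
\[
 M(\xi_j)\subset2M(\Gamma(\xi))\subset\{y:|y\cdot N(\xi)|\le8/R\}.
\]
By \eqref{eq:flat}, $\int|F_j|^2w\lesssim R^{-1}\int|\widehat F_j|^2m$. Now
apply Theorem~\ref{thm:square}.
\end{proof}

\section{Graphs of negative curvature}\label{sec:negative}

In this section $n=3$. The tangent groups may now follow a line in the
surface. Such lines have only two possible directions at each point, so the
strips around them have bounded overlap. Flat strips play a similar role in
\cite{GMO}.

Put $\bar w_R(v)=\sup_zR^{-1}\int_{-R}^Rw(z+t(-v,1))\dd t$ for $v\in\R^2$.

\begin{proposition}\label{prop:poly}
For $k\ge2$, $\gamma>0$ and $L\ge2$ there is $C=C(k,\gamma,L)$ with the
following property. Let $\phi$ be a polynomial on $\R^2$ of degree at most
$k$, with coefficients bounded by $L$. Let $R\ge1$, and let $F$ be a Schwartz
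function with spectrum in
\[
 \{(\xi,s):|\xi|\le L,\ |\det D^2\phi(\xi)|\ge1/L,\ |s-\phi(\xi)|\le L/R\}.
\]
Then, for $w\in\W_3(A)$,
\begin{equation}\label{eq:poly}
 \int|F|^2w\le CA^CR^\gamma\,\mathcal I(F),\qquad
 \mathcal I(F)=\int|\widehat F(\xi,s)|^2\,\bar w_R(\nabla\phi(\xi))\dd\xi\dd s.
\end{equation}
\end{proposition}

\begin{proof}
Fix $k$, and call $\gamma$ admissible if the assertion holds for every $L$.
Write $F=\sum_jF_j$ using a smooth partition of unity in $\xi$ at scale
$R^{-1/2}$. By \eqref{eq:flat}, $\sum_j\int|F_j|^2w\lesssim\mathcal I(F)$.
So $\gamma=1$ is admissible. Suppose the infimum $\gamma_0$ of the admissible
exponents is positive. Let $\gamma>\gamma_0$, and put
\[
 \epsilon=\gamma_0/7,\qquad K=R^{\gamma_0/(4C_1(3,\epsilon))},\qquad
 \eta=K^{-\epsilon}.
\]
We may assume $R$ is large. After a bounded decomposition, the frequencies
$\xi$ lie in a small disc $Q$, with $D^2\phi$ as close as we wish to a
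constant matrix on $10Q$. In particular $\nabla\phi$ is bi-Lipschitz there.

Let $N_j$ be the upward normal at a point of the $j$-th piece. Conditions (a)
and (b) of Section~\ref{sec:transverse} hold, the second by Taylor's theorem.
Group the pieces by squares of side $1/K$, with centres $\xi_\tau$, and apply
Proposition~\ref{prop:broad}.

\emph{Rescaling.}
Let $\xi=\xi_0+T\xi'$, with $|\det T|=\beta\ge1/R$, and put
\[
 \phi'(\xi')=\beta^{-1}\bigl(\phi(\xi)-\phi(\xi_0)
 -\nabla\phi(\xi_0)\cdot T\xi'\bigr).
\]
This preserves $\det D^2\phi$. The corresponding physical map sends
$(-\nabla\phi(\xi),1)$ to $\beta(-\nabla\phi'(\xi'),1)$. So \eqref{eq:poly}
keeps its form, with $\beta R$ in place of $R$. The coefficients of $\phi'$
are bounded in two cases. One is $T=\beta^{1/2}I$. The other is
$T=\operatorname{diag}(1,\beta)$, in orthonormal coordinates in which
$\partial_1^2\phi=O(\beta)$ on a unit segment through $\xi_0$ in the first
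direction. Thus
\begin{equation}\label{eq:rescale}
 \int|G|^2w\lesssim A^C(\beta R)^\gamma\,\mathcal I(G)
\end{equation}
if $G$ is a sum of pieces over a square of side $O(\beta^{1/2})$, or over a
strip of width $O(\beta)$ about such a line.

Fix a cube $B$ and an attached plane $V$ with at least one tangent group.
After rotating $\xi$ and subtracting a bounded linear function from $\phi$,
we may assume $V=\{x_1=0\}$. The tangent groups then satisfy
$|\partial_1\phi(\xi_\tau)|\lesssim1/K$. Call such a group \emph{curved} if
$|\partial_1^2\phi(\xi_\tau)|\ge\eta$, and \emph{straight} otherwise.

\emph{Curved groups.}
We claim that any set $\mathcal T$ of curved groups satisfies
\begin{equation}\label{eq:curved}
 \int_B\Bigl|\sum_{\tau\in\mathcal T}F_\tau\Bigr|^2w
 \lesssim A^CK^{7\epsilon}\sum_{\tau\in\mathcal T}\int|\psi_BF_\tau|^2w.
\end{equation}
At a cost $O(\eta^{-4})$, the centres lie in a square whose side is a small
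multiple of $\eta^2$. Within distance comparable to $\eta$ of this square,
$|\partial_1^2\phi|\ge\eta/2$. So $\partial_1\phi=0$ has a solution
$\xi_1=a(\xi_2)$ on an interval $I$ of length comparable to $\eta^2$, whose
middle half contains the second coordinates of the centres. Put
$h(\xi_2)=\phi(a(\xi_2),\xi_2)$. Then $h''=\det D^2\phi/\partial_1^2\phi$.
After a reflection in $s$ if needed, $1\lesssim h''\lesssim1/\eta$.

On the spectrum of $\psi_BF_\tau$,
\[
 |\xi_2-\xi_{\tau,2}|\lesssim K^{-1},\qquad
 |\xi_1-a(\xi_2)|\lesssim(\eta K)^{-1},\qquad
 |s-h(\xi_2)|\le\delta:=C(\eta K)^{-2}.
\]
Consider the planar convex body
$\{(\xi_2,s):\xi_2\in I,\ h(\xi_2)-8\delta\le s\le C\}$ and the points
$\zeta_\tau=(\xi_{\tau,2},h(\xi_{\tau,2}))$. By the upper bound on $h''$, the
projected spectrum lies in $\zeta_\tau+\frac12M(\zeta_\tau)$, and
$|M(\zeta_\tau)|\gtrsim K^{-3}$. By the lower bound, $M(\zeta_\tau)$ has
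width $O(\delta^{1/2})$ in $\xi_2$. An interval of this length contains the
second coordinates of $O(\eta^{-2})$ centres. Hence the restrictions to each
translate of $V$ split into $O(\eta^{-2})$ families that are $2$-adapted.
Theorem~\ref{thm:square} in the plane, with exponent $\epsilon/3$, proves
\eqref{eq:curved}.

\emph{Straight groups.}
If there is one, then $|\partial_1\partial_2\phi|\gtrsim1$ and
$\partial_1^2\phi$ is small throughout $10Q$. The tangent centres therefore
lie within $O(1/K)$, vertically, of a graph $\xi_2=g(\xi_1)$ on which
$\partial_1\phi=0$. The straight centres lie over the set
\[
 \{\xi_1:|\partial_1^2\phi(\xi_1,g(\xi_1))|\le2\eta\}.
\]
This set is semialgebraic of complexity $O_k(1)$, so it is a union of $O(1)$
intervals. On each such interval $I$ we have $|g'|\lesssim\eta$. The centres
over $I$ thus lie within $O(\eta)$ of a horizontal segment of length $|I|$,
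on which $|\partial_1^2\phi|\lesssim\eta$. If $|I|\ge\eta^{1/(2k)}$, then the
polynomial $\partial_1^2\phi$ is $O(\eta|I|^{-k})=O(\eta^{1/2})$ on any fixed
bounded part of the line containing the segment.

Define a family $\Theta$, independent of $B$ and $V$, as follows. It contains
the grid squares of side $\eta^{1/(2k)}$. From an $\eta^{1/2}$-net of the
lines meeting $2Q$, keep those along which the second derivative of $\phi$ is
at most $C\eta^{1/2}$ in modulus for $|\xi|\le2L$. Put their
$C\eta^{1/2}$-neighbourhoods in $\Theta$. We have shown that $O(1)$ members
of $\Theta$ cover the straight centres. Since $D^2\phi$ is nondegenerate, the
strips through a point of $2Q$ make an angle $O(\eta^{1/2})$ with one of at
most two null directions. So the members of $\Theta$, and their doubles, have
bounded overlap in $2Q$.

\emph{Summation.}
For each $B$, choose $O(1)$ members of $\Theta$ covering the straight centres
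for all the attached planes. Consider the sum of all $F_\tau$ with centres in
their union. By inclusion and exclusion, it is a signed sum of $O(1)$
functions $F_\theta=\sum_{\xi_\tau\in\theta}F_\tau$, where $\theta$ is an
intersection of boundedly many members of $\Theta$. These intersections have
bounded overlap and do not depend on $B$. By \eqref{eq:rescale}, their total
contribution is
\[
 \lesssim\sum_\theta\int|F_\theta|^2w
 \lesssim A^C(\eta^{1/k}R)^\gamma\,\mathcal I(F).
\]
Every remaining group is curved for an attached plane, or lies in
$\mathcal G_B$. Use \eqref{eq:curved} and \eqref{eq:rescale} with
$\beta=K^{-2}$ for the former, and Proposition~\ref{prop:broad} for the
latter. Altogether,
\[
 \int|F|^2w\lesssim A^C\bigl(K^{C_1}R^\epsilon+K^{-\gamma_0}R^\gamma
 +K^{-\epsilon\gamma_0/k}R^\gamma\bigr)\mathcal I(F).
\]
For $\gamma$ close to $\gamma_0$ this gives an admissible exponent below
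$\gamma_0$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:Wnegative}
If $\phi$ is smooth and $\det D^2\phi\ne0$ near the closure of a disc
$Q\subset\R^2$, then \eqref{eq:W} holds.
\end{proposition}

\begin{proof}
For bounded $R$ this follows from \eqref{eq:flat}. Otherwise split $F$ over
squares of side $R^{-\epsilon}$, at a cost $O(R^{2\epsilon})$. On each
square, a Taylor polynomial of degree $k\ge2+1/\epsilon$ approximates $\phi$
in $C^1$ within $O(1/R)$. Since $F$ has bounded spectrum, $w$ may be replaced
by $w'=\av w_1$. By \eqref{eq:av},
$\overline{w'}_R(v)\lesssim R^{-1}w_R^*(N(\xi))$ whenever
$|v-\nabla\phi(\xi)|\lesssim1/R$. Apply Proposition~\ref{prop:poly} to $w'$.
\end{proof}

For an indefinite form and $n\ge4$ there is a continuum of null directions.
The strips then have unbounded overlap, and this proof does not apply.

\section{Transfer to the hypersurfaces}\label{sec:transfer}

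\subsection{Removal of the local loss}

We use sparse families of balls, following Tao \cite{tao}. The measure need
not have Fourier decay. In its place, we discard the few frequencies whose
normals point from one ball to another.

\begin{proposition}\label{prop:global}
Let $Q\subset\R^d$ be a ball, and let $\rho\ge0$ on $Q$. Suppose that $\phi$
is Lipschitz on $2Q$, that \eqref{eq:W} holds, and that
\begin{enumerate}
\item[(i)] $|\phi|+|\nabla\phi|\le L$ on $2Q$;
\item[(ii)] $D^2\phi$ is a measure with variation at most $L\ell^{d-1}$ on
each cube of side $\ell$ in $2Q$;
\item[(iii)] $\int_Qh(\nabla\phi)\rho^{n+1}\dd\xi\le\int_{\R^d}h$ for all
Borel $h\ge0$.
\end{enumerate}
Let $\mu$ be the pushforward of $\rho\dd\xi$ under $\Gamma$. Then
$\E_\mu:L^p(\mu)\to L^q(\R^n)$ is bounded when both inequalities in
\eqref{eq:region} are strict. The bound depends only on $n,p,q,Q,L$ and the
constants in \eqref{eq:W}.
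\end{proposition}

\begin{proof}
By (i) and (iii), $\mu$ has mass $O(1)$. The pair $(p_c,p_c)$ lies on the
Knapp line. By H\"older's inequality and interpolation with
$L^1\to L^\infty$, it suffices to treat $p=p_c$ and $q>p_c$. Let
$\norm f_{L^{p_c}(\mu)}=1$ and $F=\E_\mu f$, so that $|F|\lesssim1$. Let $X$
be a set of $M\ge2$ points, at mutual distances at least one, on which
$|F|\ge\lambda$. It is enough to prove
\begin{equation}\label{eq:count}
 M\lesssim_\delta\lambda^{-p_c-\delta}\qquad(\delta>0).
\end{equation}

\emph{Exceptional normals.}
For $v\in\R^d$, let $s(v)$ be the minimum of $|x+tv|/|(x,t)|$ over the
nonzero $(x,t)\in X-X$. For small $\eta$, the set
$\{|v|\le L:s(v)<2\eta\}$ is covered by $M^2$ balls of radius $O(\eta)$. By
(iii) and H\"older's inequality, the frequencies with $s(\nabla\phi)<2\eta$
contribute $O((M^2\eta)^{1/(2n)})$ to $F$. Take $\eta=c\lambda^{2n}M^{-2}$
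with $c$ small, and set $f=0$ at these frequencies. Now $|F|\ge\lambda/2$ on
$X$.

\emph{Sparse balls.}
Fix an integer $J$ and put $D=M\eta^{-2}$. For each $z\in X$ there is
$1\le j\le J$ with
\[
 \#\bigl(X\cap B(z,D^{j+1})\bigr)\le M^{1/J}\#\bigl(X\cap B(z,D^j)\bigr).
\]
One $j$ serves at least $M/J$ points. Among these choose a maximal
$D^{j+1}$-separated set $\{z_k\}$. Put $X_k=X\cap B(z_k,D^j)$ and $R=2D^j$.
Then
\begin{equation}\label{eq:sparse}
 M':=\sum_k\#X_k\ge M^{1-1/J}/J,\qquad R\lesssim(M/\lambda)^{C_nJ}.
\end{equation}

Cut $\R^d$ into cubes $b$ of side $c/R$, with $c$ small, and let $F_b$ be the
contribution of $b$ to $F$. We claim that
\begin{equation}\label{eq:bessel}
 \sum_k|F_b(z_k+y)|^2\lesssim|b|\int_b|f\rho|^2\dd\xi\qquad(y\in\R^n).
\end{equation}
Let $\chi_b\ge0$ be a standard bump on $2b$, equal to one on $b$. Let
$0\le a\le1$ be $O(1/\eta)$-Lipschitz, with $a=0$ where $s\le\eta$ and $a=1$
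where $s\ge2\eta$. Consider the Gram matrix of the functions
$e^{iz_k\cdot\Gamma}$ for the measure $a(\nabla\phi)\chi_b\dd\xi$. Its
diagonal entries are $O(|b|)$. For $z=(x,t)=z_k-z_l\ne0$, the field
\[
 V(v)=a(v)\,\frac{x+tv}{|x+tv|^2}
\]
has size and Lipschitz constant $O(\eta^{-2}|z|^{-1})$. One integration by
parts bounds the corresponding entry by the total variation of the derivative
of $\chi_bV(\nabla\phi)$. By (ii), this is
$O(R|b|\eta^{-2}|z|^{-1})=O(|b|/M)$. The Gram matrix thus has norm $O(|b|)$,
which proves \eqref{eq:bessel}.

\emph{The weighted estimate.}
Let $w_k$ be the weight of Proposition~\ref{prop:majorant} for the union of
the unit balls about $X_k$, and put $W=\max_k(w_k)_R^*$. Fix a Schwartz
function $\psi$ with spectrum in $B(0,1/4)$ and $|\psi|\ge1$ on the unit
ball. Put $\psi_k=\psi((\cdot-z_k)/R)$. Since $\psi_kF$ has bounded spectrum,
\eqref{eq:A1} gives
\[
 \lambda^2\#X_k\lesssim\int|\psi_kF|^2\av{w_k}_1
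 \lesssim\log R\int|\psi_kF|^2w_k.
\]
The spectra of the $\psi_kF_b$ have bounded overlap as $b$ varies. Each of
their points is within $1/R$ of every point of $\Gamma(b\cap Q)$. Therefore
\eqref{eq:W} and \eqref{eq:bessel} give, for every $\epsilon>0$,
\[
 \lambda^2M'\lesssim R^{\epsilon-1}\sum_b\inf_{b\cap Q}W(N)
 \sum_k\norm{\psi_kF_b}_2^2
 \lesssim R^\epsilon\int_Q|f|^2\rho^2\,W(N)\dd\xi.
\]
By H\"older's inequality, (i), (iii) and Proposition~\ref{prop:majorant}, the
last integral is at most
\[
 \Bigl(\int_QW(N)^n\rho^{n+1}\Bigr)^{1/n}
 \lesssim\Bigl(\sum_k\int_{S^{n-1}}\bigl((w_k)_R^*\bigr)^n\Bigr)^{1/n}
 \lesssim(\log R)^2(M')^{1/n}.
\]
Hence $M'\lesssim R^{4\epsilon}\lambda^{-p_c}$. In view of
\eqref{eq:sparse}, taking $J$ large and then $\epsilon$ small proves
\eqref{eq:count}.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
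An invertible affine map $T$ multiplies affine surface measure by
$|\det T|^{(n-1)/(n+1)}$; see \cite[Section~10.5]{schneider}. The asserted
inequality is therefore affine invariant, and we may assume
$B(0,1)\subset\Omega\subset\overline B(0,n)$.

The boundary is then covered by $O_n(1)$ rotated graphs over
$Q=B^d(0,1/4)$. Each is given by a convex function $\phi$ with $|\phi|\le n$
on $B^d(0,1)$. This implies (i). It also implies (ii), since the variation of
$D^2\phi$ is controlled by its trace, to which the divergence theorem
applies. In these coordinates $\mu_\Omega$ has density
$\rho=(\det D^2\phi)^{1/(n+1)}$, with the pointwise Alexandrov Hessian. The
gradient of a convex function is injective on the set where this Hessian is
invertible, so the area formula gives (iii). Apply
Propositions~\ref{prop:Wconvex} and~\ref{prop:global}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:negative}]
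Cover $S$ by finitely many smooth graphs on which $\det D^2\phi<0$ and
$\nabla\phi$ is injective. Apply Propositions~\ref{prop:Wnegative}
and~\ref{prop:global} with $\rho=|\det D^2\phi|^{1/4}\asymp1$.
\end{proof}

The Knapp line now follows by the bilinear interpolation also used in
\cite{kim,chung}. The uniformity it requires is supplied by
Theorem~\ref{thm:convex}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Necessity is Proposition~\ref{prop:nec}, and the case $q=\infty$ is trivial.
Since $\sigma$ is finite, it remains to treat the Knapp line with
$p_c<q<\infty$.

Following \cite{TVV}, call a smooth $\phi$ on $[-1,1]^d$ elliptic if
$\phi(0)=0$, $\nabla\phi(0)=0$, its derivatives up to a fixed large order
obey a fixed bound, and $D^2\phi$ is within a fixed small distance of the
identity. Finitely many affine images of elliptic graphs cover $S$. Let $\E$
be the extension operator of such a graph, with measure $\dd\xi$. Let
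$\mathcal B$ be the set of $(1/p,1/r)\in[0,1]^2$ for which
\[
 \norm{\E f\,\E g}_r\lesssim\norm f_p\norm g_p
\]
holds uniformly for elliptic $\phi$, and for $f,g$ supported in subcubes of
size and separation comparable to one. We use two results of Tao, Vargas and
Vega. First, $P=(\frac{3n-2}{4n},\frac12)$ belongs to $\mathcal B$
\cite[Theorem~2.3]{TVV}. Second, if $1<p,q<\infty$ satisfy \eqref{eq:region}
and $(1/p,2/q)$ is interior to $\mathcal B$, then $\E:L^p\to L^q$ is bounded
for every elliptic $\phi$ \cite[Theorem~2.2]{TVV}.

An elliptic graph lies in the boundary of a convex body of volume $O(1)$, and
its affine measure is comparable to $\dd\xi$. By Theorem~\ref{thm:convex} and
H\"older's inequality, $(1/p_c,y)\in\mathcal B$ for $0\le y<2/p_c$. Also
$(1,0)\in\mathcal B$, and $\mathcal B$ is convex by interpolation.

In these coordinates the Knapp exponents form the open segment from $(1,0)$
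to $(1/p_c,2/p_c)$. Since $n\ge3$, this segment crosses the height $1/2$. It
does so at the abscissa
\[
 \frac{3n-5}{4(n-1)}=\frac{3n-2}{4n}-\frac1{2n(n-1)}.
\]
Thus $P$ and $(1/p_c,0)$ lie strictly on opposite sides of the segment. The
segment is therefore interior to $\mathcal B$, and the theorem follows.
\end{proof}

\end{document}
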